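\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Uniqueness theorems]{Uniqueness theorems for double trigonometric series summed over restricted rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider double trigonometric series whose rectangular partial sums tend to zero at every point when the ratio between the sides of the rectangles is restricted. We construct a non-trivial series of this kind for which the ratio may be as large as $(\log N)^a$, where $N$ is the shorter side and $0<a<1$. This answers the uniqueness problem for restricted rectangular convergence in the negative, in every dimension $d\geq2$. In the opposite direction, we prove that all coefficients of the double series vanish if ratios up to $N^a$ are admitted for some $a>0$. This strengthens the theorem of Ash and Welland, which requires all rectangles. Both results come from a study of distributions concentrated near finitely many points.
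\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ and consider a double trigonometric series
\[
T\sim\sum_{(m,n)\in\Z^2}c_{mn}e^{i(mx+ny)},\quad (x,y)\in\T^2,
\]
with arbitrary complex coefficients. Its rectangular partial sums are
\[
S_{M,N}T(x,y)=\sum_{|m|\leq M}\sum_{|n|\leq N}c_{mn}e^{i(mx+ny)}.
\]
By Cantor's theorem, a trigonometric series in one variable which converges to zero everywhere has only zero coefficients. In two variables one has to specify which of the sums $S_{M,N}T$ are taken into account.

We call $T$ a \emph{null series for the eccentricity $E$} if $S_{M,N}T(x,y)\to0$ at every point of $\T^2$ as $\min(M,N)\to\infty$ subject to
\[
\frac{\max(M,N)}{\min(M,N)}\leq E(\min(M,N)).
\]
The larger the function $E$, the stronger is this requirement. The choice $E=\infty$ gives unrestricted rectangular convergence, and then $T=0$ by a theorem of Ash and Welland \cite{AWe}. A series which is a null series for every constant eccentricity is said to converge \emph{restrictedly rectangularly} to zero. Whether such a series must vanish is one of the open uniqueness problems surveyed by Ash and Wang \cite{AWsurvey}. Our first result shows that it need not, even if the eccentricity is allowed to grow.

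\begin{theorem}\label{thm:example}
Let $0<a<1$. There is a null series for the eccentricity $E(N)=(\log N)^a$ with $c_{00}\neq0$.
\end{theorem}

The series is explicit and is a product of two series in one variable. It shows that uniqueness fails for restricted rectangular convergence in all dimensions $d\geq2$ (see Corollary \ref{cor:dim}).

We next ask how many rectangles are needed to restore uniqueness. Any power of the shorter side turns out to be enough.

\begin{theorem}\label{thm:unique}
Let $a>0$ and let $T$ be a null series for the eccentricity $E(N)=N^a$. Then $c_{mn}=0$ for all $m,n\in\Z$.
\end{theorem}

No assumption is made on the size of the coefficients. The main step is to show that a suitable localization of $T$ has coefficients of polynomial growth (see Theorem \ref{thm:poly}). We do not decide what happens for eccentricities between those of the two theorems, such as $(\log N)^a$ with $a\geq1$, and we prove Theorem \ref{thm:unique} in two variables only.

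Uniqueness for unrestricted rectangular convergence was extended to all dimensions by Tetunashvili \cite{Tet} and by Ash, Freiling and Rinne \cite{AFR}. For circular sums it is due to Shapiro \cite{Shapiro} and Cooke \cite{Cooke}, and for spherical sums in higher dimensions to Bourgain \cite{Bourgain}. A basic difficulty with restricted convergence is that the coefficients need not be bounded. Cohen \cite{Cohen} showed that they grow more slowly than exponentially, and Ash and Wang \cite{AWCL} showed that nothing better holds for everywhere convergent series. In one variable, Kozlov constructed a non-trivial series for which a subsequence of the partial sums tends to zero everywhere, and Kozma and Olevski\u{\i} \cite{KO} did so with coefficients tending to zero. From \cite{KO} we take the device of placing the support of a series where an earlier partial sum is small, as well as the $L^2$ argument in Section \ref{sec:unique}.

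Related ideas appear in the work of Olofsson and Wittsten \cite{OW} on weighted harmonic functions in the half-plane. They trace every obstruction to uniqueness back to a distribution supported at one point, that is, to a finite sum of derivatives of a Dirac mass \cite[Section 5]{OW}. Such an obstruction is detected by its term of highest order, unless it is examined only at rational angles where a polynomial $\operatorname{Im}(z^k)$ vanishes \cite[Section 8]{OW}. Derivatives of Dirac masses and rational angles also enter our construction, and Corollary \ref{cor:top} resembles this detection by the term of highest order, although no theorem from \cite{OW} is needed.

For Theorem \ref{thm:example} we exploit vanishing at rational angles. We multiply a function by $1-\cos qt=2(\operatorname{Im}e^{iqt/2})^2$ and later replace the product by derivatives of Dirac masses at the angles $2\pi j/q$, where it vanishes. The replacement creates very large partial sums. It is carried out alternately in the two variables, so that one factor of the series is very small whenever the other one is being changed. This is done in Sections \ref{sec:dirac} and \ref{sec:example}.

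For Theorem \ref{thm:unique} we show that very large coefficients force a piece of the series to be supported near finitely many points. The size of such a piece must be visible at high frequencies in both variables, where a Cantor--Lebesgue theorem forbids it. This is done in Sections \ref{sec:local} and \ref{sec:thin}, and the proof is completed in Section \ref{sec:unique}.

\section{Derivatives of Dirac masses at rational angles}\label{sec:dirac}

In this section we construct the functions from which the series in Theorem \ref{thm:example} is made. For a series $U\sim\sum\hat U(m)e^{imt}$ and a real number $N\geq0$ we write
\[
S_NU=\sum_{|m|\leq N}\hat U(m)e^{imt},\qquad \|U\|=\sum_{m\in\Z}|\hat U(m)|.
\]
We denote by $G(q)\subset\T$ the set of angles $2\pi j/q$, $j\in\Z$.

\begin{lemma}\label{lem:taylor}
Let $u\in C(\T)$ and let $q,J$ be positive integers. There is a finite linear combination $w=w[u;q,J]$ of derivatives of Dirac masses, located at points of $G(q)$ within distance $\pi/q$ of $\supp u$, such that
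\[
|\hat w(m)-\hat u(m)|\leq\|u\|_\infty\Big(\frac{e\pi|m|}{qJ}\Big)^J,\quad m\in\Z.
\]
\end{lemma}

\begin{proof}
For real $t$ let $t^*$ be a nearest multiple of $2\pi/q$, and set
\[
\langle w,\psi\rangle=\frac1{2\pi}\int_0^{2\pi}u(t)\sum_{j=0}^{J-1}\frac{\psi^{(j)}(t^*)}{j!}(t-t^*)^j\,dt,\quad\psi\in C^\infty(\T).
\]
For $\psi(t)=e^{-imt}$ the Taylor polynomial in the integral differs from $\psi(t)$ by at most $(\pi|m|/q)^J/J!$, and $J!\geq(J/e)^J$.
\end{proof}

Let $\mu=\mu[r,\rho]$ be the $r$-fold convolution of the uniform probability measure on $[-\rho/r,\rho/r]$. It is supported in $[-\rho,\rho]$, and convolution with $\mu$ multiplies the $m$-th Fourier coefficient by $\hat\mu(m)=(\sin(m\rho/r)/(m\rho/r))^r$. Thus
\begin{equation}\label{eq:spline}
|\hat\mu(m)|\leq\min\Big\{1,\Big(\frac r{\rho|m|}\Big)^r\Big\},\qquad|1-\hat\mu(m)|\leq\frac{m^2\rho^2}{r}.
\end{equation}

Fix $0<a<1$, put $\Phi(t)=t(\log t)^a$, and choose an integer $p\geq3$ with $a(p+1)<p-2$. Starting from a large integer $A_0$, we define
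\[
A_{k+1}=2^{A_k^{p+1}},\quad q_k=A_k^p,\quad D_{k}=20q_kA_{k-1}^2,\quad L_{k+1}=\frac{q_kq_{k-1}}{24},
\]
the last two for $k\geq1$. The estimates below hold for all $k$ once $A_0$ is large enough in terms of $a$ and $p$. We use freely that fixed powers of $A_k$ are negligible compared with $A_{k+1}$ and with $e^{q_k}$. Since $L_{k+1}/D_k=A_{k-1}^{p-2}/480$ and $\log D_k\leq(p+1)A_{k-1}^{p+1}$, the choice of $p$ gives
\begin{equation}\label{eq:DL}
\Phi(D_k)\leq L_{k+1},\quad k\geq1.
\end{equation}

We set $u_k(t)=1-\cos q_kt$ for $k=0,1$, and for $k\geq2$ we define
\begin{align*}
w_k&=w[u_{k-2};q_{k-2},q_{k-1}],&v_k&=w_k*\mu[3q_{k-1},q_{k-1}^{-2}],\\
f_k&=v_k*\mu[3q_k,A_{k-1}^{-2}],&u_k(t)&=f_k(t)(1-\cos q_kt).
\end{align*}
The next lemma shows in particular that $u_k$ is continuous, so that the recursion makes sense.

\begin{lemma}\label{lem:norm}
For $k\geq2$ we have $\|u_k\|\leq A_k$ and
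\begin{gather}
|\hat w_k(m)-\hat u_{k-2}(m)|\leq A_{k-2}\Big(\frac{|m|}{eL_k}\Big)^{q_{k-1}},\label{eq:w}\\
\sum_m(1+|m|)|\hat v_k(m)|\leq A_k/2,\label{eq:v}\\
\|S_{L_k}(u_k-u_{k-2})\|\leq A_{k-1}^{-2},\label{eq:close}\\
\|S_Mu_k\|\leq\|S_Mw_k\|+M,\quad M\geq1.\label{eq:SM}
\end{gather}
\end{lemma}

\begin{proof}
Assume by induction that $\|u_{k-2}\|\leq A_{k-2}$, and put $J=q_{k-1}$. Since $e^2\pi<24$, Lemma \ref{lem:taylor} gives \eqref{eq:w}. Hence $|\hat w_k(m)|\leq A_{k-2}(1+|m|)^J$. By \eqref{eq:spline} the multiplier which takes $w_k$ to $v_k$ has modulus at most $(6J^3/(1+|m|))^{3J}$. The sum in \eqref{eq:v} is therefore at most $3A_{k-2}(6J^3)^{3J}$, which is less than $2^{JA_{k-1}}/2=A_k/2$. This proves \eqref{eq:v}, and $\|u_k\|\leq2\|v_k\|\leq A_k$ follows.

From \eqref{eq:v} we also obtain
\begin{equation}\label{eq:cos}
\|S_M(f_k\cos q_kt)\|\leq\sum_{|m|\geq q_k-M}|\hat v_k(m)|\leq A_k/q_k,\quad M\leq q_k/2.
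\end{equation}
For $M>q_k/2$ the left side is at most $A_k/2\leq M$. Since $|\hat f_k|\leq|\hat w_k|$, this proves \eqref{eq:SM}.

Finally, let $L=L_k$. By \eqref{eq:w} we have $\|S_L(w_k-u_{k-2})\|\leq3LA_{k-2}e^{-J}\leq A_{k-1}^{-3}$, so that $\|S_Lw_k\|\leq2A_{k-2}$. By \eqref{eq:spline},
\[
\|S_L(f_k-w_k)\|\leq2A_{k-2}L^2(J^{-4}+q_k^{-1})\leq2A_{k-1}^{-3}.
\]
By \eqref{eq:cos} we have $\|S_L(u_k-f_k)\|\leq A_{k-1}^{-3}$. These three estimates add up to \eqref{eq:close}.
\end{proof}

We next show that at each point the function $u_k$ is eventually small compared with the reciprocal of the norm of its successor.

\begin{lemma}\label{lem:point}
For every $t\in\T$ we have $|u_k(t)|\leq A_{k+1}^{-2}$ for all large $k$.
\end{lemma}

\begin{proof}
The support of $u_{k+2}$ lies within distance $2A_{k+1}^{-2}$ of $G(q_k)$, and within distance $\pi/q_k+2A_{k+1}^{-2}$ of $\supp u_k$. Consequently, if $j>k$ has the same parity as $k$, then $\supp u_j$ lies within distance
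\[
2A_{k+1}^{-2}+\sum_{i\geq k+2}(\pi/q_i+2A_{i+1}^{-2})\leq3A_{k+1}^{-2}
\]
of $G(q_k)$. Now consider indices of one parity. If $t\in\supp u_j$ for only finitely many of them, there is nothing to prove. Otherwise $t$ is within $3A_{k+1}^{-2}$ of $G(q_k)$ for every $k$ of this parity. The factor $1-\cos q_kt$ vanishes on $G(q_k)$, and we obtain
\[
|u_k(t)|\leq9A_kq_k^2A_{k+1}^{-4}\leq A_{k+1}^{-2}.\qedhere
\]
\end{proof}

The last lemma says that the decay of the coefficients of $u_k$ outweighs the growth of those of $u_{k+1}$.

\begin{lemma}\label{lem:tail}
Let $k\geq2$, $N\geq D_k$ and $1\leq M\leq\Phi(N)$. Then
\[
\|u_k-S_Nu_k\|\,\big(1+\|S_Mu_{k+1}\|\big)\leq A_k^{-1}.
\]
\end{lemma}

\begin{proof}
Put $\tau=N/D_k\geq1$. Since $N\geq2q_k$, only coefficients $\hat f_k(m)$ with $|m|>N/2$ contribute to $u_k-S_Nu_k$. By \eqref{eq:spline} and \eqref{eq:v},
\[
\|u_k-S_Nu_k\|\leq A_k\Big(\frac{6q_kA_{k-1}^2}{N}\Big)^{3q_k}\leq A_k(3\tau)^{-3q_k}.
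\]
The function $\Phi(t)/t^2$ decreases for $t\geq e$, so $M\leq L_{k+1}\tau^2$ by \eqref{eq:DL}. From \eqref{eq:w} and \eqref{eq:SM} we get
\[
1+\|S_Mu_{k+1}\|\leq6A_{k-1}L_{k+1}\tau^{2q_k+2}.
\]
Since $2q_k+2\leq3q_k$, the product is at most $6A_kA_{k-1}L_{k+1}3^{-3q_k}\leq A_k^{-1}$.
\end{proof}

\section{A null series for logarithmic eccentricity}\label{sec:example}

We now assemble the functions $u_k$ into a double series.

\begin{proof}[Proof of Theorem \ref{thm:example}]
By \eqref{eq:close} the Fourier coefficients of $u_k$ converge as $k\to\infty$ through even values, and also through odd values. Let $U_0$ and $U_1$ be the two limiting series. If $i\in\{0,1\}$ has the parity of $k$, then
\begin{equation}\label{eq:limit}
\|S_N(U_i-u_k)\|\leq2A_{k+1}^{-2},\quad N\leq L_{k+2}.
\end{equation}
In particular $|\hat U_i(0)-1|<1$. We set $c_{mn}=\hat U_0(m)\hat U_1(n)$. Then $c_{00}\neq0$ and
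\[
S_{M,N}T(x,y)=S_MU_0(x)\,S_NU_1(y).
\]

Fix $(x,y)$, and let $M,N$ be large with $\max(M,N)\leq\Phi(\min(M,N))$. Define $k$ by $D_k\leq\min(M,N)<D_{k+1}$. By \eqref{eq:DL} both $M$ and $N$ are at most $L_{k+2}$. Assume first that $k$ is odd. By \eqref{eq:limit} and Lemma \ref{lem:point},
\begin{align*}
|S_NU_1(y)|&\leq3A_{k+1}^{-2}+\|u_k-S_Nu_k\|,\\
|S_MU_0(x)|&\leq1+\|S_Mu_{k+1}\|\leq2A_{k+1}.
\end{align*}
Since $N\geq D_k$ and $M\leq\Phi(N)$, Lemma \ref{lem:tail} gives
\[
|S_{M,N}T(x,y)|\leq6A_{k+1}^{-1}+A_k^{-1}.
\]
For even $k$ the same estimate holds with the two variables interchanged. The right side tends to zero as $\min(M,N)\to\infty$.
\end{proof}

\begin{cor}\label{cor:dim}
Let $d\geq2$. There is a non-trivial trigonometric series on $\T^d$ such that, for every $\lambda\geq1$, its rectangular partial sums $S_{N_1,\dots,N_d}$ tend to zero at every point as $\min N_j\to\infty$ with $\max N_j\leq\lambda\min N_j$.
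\end{cor}

\begin{proof}
Regard the series from Theorem \ref{thm:example} as a series in $d$ variables which depends on the first two only.
\end{proof}

\section{Growth and localization of null series}\label{sec:local}

From now on $T$ is a null series for the eccentricity $N^a$, where $a>0$. We fix exponents $b$ and $\beta$ with
\[
\frac1{1+a}<b<\beta^2,\qquad\frac12<\beta<1.
\]
In this section we show that $T$ has a support and can be multiplied by cut-off functions.

We write $\hat T(\xi)=c_{mn}$ and $|\xi|=\max(|m|,|n|)$ for $\xi=(m,n)$, and $S_N=S_{N,N}$ on $\T^2$. The \emph{rows} and \emph{columns} of a double series $V$ are the single series
\[
V_{[n]}\sim\sum_m\hat V(m,n)e^{imx},\qquad V^{[m]}\sim\sum_n\hat V(m,n)e^{iny}.
\]
The letters $c$ and $C$ denote positive constants which may change from line to line.

We use the following result of Kovrijkine \cite[Lemma 1]{Kov}. Let $F$ be analytic in $|z|<5$, with $|F(0)|\geq1$ and $|F|\leq M$ for $|z|\leq4$. Let $I$ be a real interval of length one containing $0$, and let $Z\subset I$ have measure $|Z|>0$. Then
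\[
\sup_I|F|\leq(C/|Z|)^{\log M/\log2}\sup_Z|F|,
\]
where $C$ is an absolute constant.

\begin{lemma}\label{lem:remez}
Let $f$ be a trigonometric polynomial of degree at most $P$, and let $|f|$ attain its maximum at $x_0$. If $Z\subset[x_0-\ell,x_0+\ell]$ has positive measure, then
\[
\|f\|_\infty\leq(C\ell/|Z|)^{C(1+P\ell)}\sup_Z|f|.
\]
\end{lemma}

\begin{proof}
Apply the quoted result to $F(z)=f(x_0+2\ell z)/f(x_0)$, using the bound $|f(z)|\leq\|f\|_\infty e^{P|\operatorname{Im}z|}$.
\end{proof}

Let $\cR$ be the set of pairs of positive integers $(M,N)$ with $M\geq N^b$ and $N\geq M^b$. The next lemma is a version of Cohen's estimate \cite{Cohen}.

\begin{lemma}\label{lem:CL}
As $(M,N)\to\infty$ in $\cR$ we have $S_MT_{[\pm N]}(x)\to0$ for every $x$, $S_NT^{[\pm M]}(y)\to0$ for every $y$, and $\hat T(\pm M,\pm N)\to0$. Moreover,
\begin{equation}\label{eq:gevrey}
|\hat T(\xi)|\leq C\exp(C|\xi|^b),\quad\xi\in\Z^2.
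\end{equation}
\end{lemma}

\begin{proof}
Recall the Cantor--Lebesgue theorem: if $N_j\to\infty$ and $\alpha_je^{iN_jy}+\alpha_j'e^{-iN_jy}\to0$ for every $y$, then $\alpha_j,\alpha_j'\to0$. All pairs within distance one of a large pair in $\cR$ satisfy the eccentricity condition. We may therefore apply the theorem to
\[
S_{M,N}T-S_{M,N-1}T=S_MT_{[N]}(x)e^{iNy}+S_MT_{[-N]}(x)e^{-iNy}
\]
with $x$ fixed, along any sequence in $\cR$. This proves the claim for rows, also with $M-1$ in place of $M$. A second application, to $S_MT_{[\pm N]}-S_{M-1}T_{[\pm N]}$, proves the claim for coefficients. Columns are treated like rows.

The functions
\[
\Gamma_1(x)=1+\sup_{(M,|n|)\in\cR}|S_MT_{[n]}(x)|,\qquad\Gamma_2(y)=1+\sup_{(|m|,N)\in\cR}|S_NT^{[m]}(y)|
\]
are thus finite, and they are lower semicontinuous. By Baire's theorem $\Gamma_1$ is bounded on an arc. Lemma \ref{lem:remez} with $\ell=\pi$ then gives $\|S_MT_{[n]}\|_\infty\leq e^{CM}$ for $n\neq0$ and $M=\lceil|n|^b\rceil$. This proves \eqref{eq:gevrey} when $|m|\leq|n|^b$. The case $|n|\leq|m|^b$ is symmetric, and the remaining coefficients are bounded.
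\end{proof}

Let $\cU$ be the class of series on $\T$ or $\T^2$ which satisfy an estimate of the form \eqref{eq:gevrey}. For $H\geq2$ let $\cG_H$ be the set of functions $\chi$ with
\[
\sum_\eta|\hat\chi(\eta)|\exp(|\eta/H|^\beta)\leq H.
\]
These sets increase with $H$, and a product of two functions in $\cG_H$ belongs to $\cG_{H^2}$. Their union $\cG$ is the Gevrey class of order $1/\beta$, which contains cut-off functions and partitions of unity (see \cite[Sections 1.3--1.4]{Hor}).

A series $U\in\cU$ acts on $\cG$ by $\langle U,\chi\rangle=\sum\hat U(\xi)\hat\chi(-\xi)$. Its support and the product $\chi U\in\cU$ are defined as for distributions, and have the usual properties. In particular, a non-zero series has non-empty support. If $\pi_1$ and $\pi_2$ are the coordinate projections, then the rows of $V$ are supported in $\pi_1\supp V$ and the columns in $\pi_2\supp V$.

For $z=(x,y)$ we put
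\[
\Gamma(z)=\Gamma_1(x)+\Gamma_2(y)+\sup_N|S_NT(z)|.
\]
The following is a form of Rajchman's localization principle in which the dependence on the cut-off function is recorded.

\begin{lemma}\label{lem:local}
There are constants $B$ and $C$ such that the following holds whenever $\chi\in\cG_H$, $V=\chi T$ and $R\geq H^B$.
\begin{enumerate}
\item $|\hat V(\xi)|\leq\exp(CR^b)$ for $|\xi|\leq R$.
\item $|\hat V(m,n)|\leq CH$ for $R^\beta\leq|m|,|n|\leq R$.
\item $|S_MV_{[n]}(x)|\leq CH^3\Gamma_1(x)$ for $R^\beta\leq M,|n|\leq R$, and similarly for columns.
\item $|S_RV(z)|\leq CH^3\Gamma(z)$, and $S_RV(z)\to0$ as $R\to\infty$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a unimodular factor, each quantity has the form
\[
\sum_{\xi\in\Omega}\hat V(\xi)e^{i\xi\cdot z}=\sum_\eta\hat\chi(\eta)e^{i\eta\cdot z}\sum_{\xi\in\Omega-\eta}\hat T(\xi)e^{i\xi\cdot z},
\]
where $\Omega\subset[-R,R]^2$ is a point, a segment or a square. If $|\eta|>R^\beta/2$, the inner sum has modulus at most $\exp(C|\eta|^{b/\beta})$ by \eqref{eq:gevrey}. For such $\eta$ we have $|\hat\chi(\eta)|\leq H\exp(-|\eta/H|^\beta)$ and $H\leq(2|\eta|)^{1/(\beta B)}$. Since $b/\beta<\beta$, these terms contribute at most $1/R$ when $B$ is large.

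Now let $|\eta|\leq R^\beta/2$. For large $B$, every pair of integers from $[R^\beta/3,2R]$ belongs to $\cR$. We bound the inner sum in each case.

In (1) we use \eqref{eq:gevrey}. In (2) the inner sum is bounded by Lemma \ref{lem:CL}. In (3) it differs from a partial sum of a row of $T$ by at most $2|\eta|$ bounded terms, so its modulus is at most $\Gamma_1(x)+C|\eta|$. In (4) it differs from $S_RT(z)$ by a signed sum of at most $4|\eta|$ partial sums of rows and columns and $4|\eta|^2$ single terms, all indexed by pairs in $\cR$. Its modulus is therefore at most $C(1+|\eta|)^2\Gamma(z)$, and for fixed $\eta$ it tends to zero as $R\to\infty$.

The lemma follows from $\sum|\hat\chi(\eta)|\leq H$, $\sum|\hat\chi(\eta)|(1+|\eta|)^2\leq CH^3$ and dominated convergence.
\end{proof}

For the rest of the paper we assume that $T\neq0$, and we seek a contradiction. The function $\Gamma$ is finite and lower semicontinuous. By Baire's theorem there is an open set $Q$ which meets $\supp T$ such that $\Gamma$ is bounded on $Q\cap\supp T$. We fix $\chi_*\in\cG$ supported in $Q$ such that
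\[
W=\chi_*T\neq0.
\]
Then $\Gamma$, $\Gamma_1$ and $\Gamma_2$ are bounded on $\supp W$, $\pi_1\supp W$ and $\pi_2\supp W$, respectively.

We also fix an even function $\varphi\geq0$ on $\R$ with integral one, supported in an interval $[-h,h]$, such that
\begin{equation}\label{eq:bump}
0\leq\hat\varphi\leq1,\qquad\hat\varphi(s)\leq\tfrac14\exp(-|s|^\beta)\quad\text{for }|s|\geq1.
\end{equation}
Such a function is obtained by convolving an even non-negative Gevrey bump with itself and dilating.

\section{Series with thin support}\label{sec:thin}

The purpose of this section is to show that the coefficients of $W$ have polynomial growth. The proof is by contradiction and involves a parameter $\Lambda$ which tends to infinity along a sequence. All objects other than $T$, $W$ and $\varphi$ may depend on $\Lambda$, and assertions are made for large $\Lambda$.

We call a quantity $X\geq0$ \emph{moderate} if $X\leq\Lambda^C$ for some $C$. We call it \emph{huge} if $X\geq\Lambda^C$ eventually for every $C$, and \emph{tiny} if $X\leq\Lambda^{-C}$ eventually for every $C$. A subset of $\T$ is \emph{thin} if it can be covered by a moderate number of arcs of tiny total length. A thin set thus behaves like a finite set at all moderate frequencies.

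We begin with series in one variable. Let $R\geq\Lambda$ be moderate, let $e^A$ be huge with $A\leq CR^b$, and put
\begin{equation}\label{eq:scales}
P=R^\beta,\qquad\ell=A/\sqrt{PR},\qquad\delta=6hA/R.
\end{equation}
Notice that $\ell\geq1/R$, $\ell\to0$ and $\delta/\ell\to0$. We consider series $U\in\cU$ on $\T$ such that
\begin{equation}\label{eq:peak1}
\log|\hat U(m)|\leq A\max(1,|m|/R)^\beta,\quad m\in\Z.
\end{equation}

\begin{lemma}\label{lem:gap}
Fix $0<\kappa\leq1$. Assume that $U$ satisfies \eqref{eq:peak1} and that
\[
\max_{|m|\leq P}|\hat U(m)|\geq e^{\kappa A},\qquad\max_{P<|m|\leq R}|\hat U(m)|\leq e^{\kappa A/2}.
\]
Let $|S_PU|$ attain its maximum at $x_0$, and put $I=[x_0-\ell,x_0+\ell]$.
\begin{enumerate}
\item The set $Z=\{x\in I:|S_PU(x)|\leq e^{2\kappa A/3}\}$ is thin, and it contains all points of $I$ at distance more than $\delta$ from $\supp U$.
\item There is $\phi\in\cG$ supported in $[-\delta,\delta]$ such that $|U*\phi(x_0)|$ is huge, $0\leq\hat\phi\leq1$, and $\hat\phi(m)\leq\exp(-(|m|/R)^\beta)$ for $|m|\geq R$.
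\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil2A\rceil$ and consider the polynomial
\[
g(t)=\sum_{j=k}^{2k}\binom{2k}{j}t^j(1-t)^{2k-j}.
\]
On $[0,1]$ we have $0\leq g\leq1$, $g(t)\leq(4t)^k$ and $1-g(t)\leq(4(1-t))^k$. Define $\phi$ by $\hat\phi(m)=g(\hat\varphi(m/R))$. This function is a linear combination of convolution powers of $R\varphi(R\,\cdot)$ of order at most $2k$, so it is supported in $[-\delta,\delta]$. By \eqref{eq:bump} we have $\hat\phi(m)\leq\exp(-k(|m|/R)^\beta)$ for $|m|\geq R$. Since $P/R\to0$, we have $1-\hat\phi(m)\leq e^{-k}$ for $|m|\leq P$.

Summing separately over $|m|\leq P$, $P<|m|\leq R$ and $|m|>R$, we obtain
\[
\|U*\phi-S_PU\|_\infty\leq3Pe^{A-k}+2Re^{\kappa A/2}+CR\leq e^{2\kappa A/3}.
\]
Since $|S_PU(x_0)|\geq e^{\kappa A}$, this proves (2). It also proves the second claim in (1), because $U*\phi$ vanishes at distance more than $\delta$ from $\supp U$.

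The trigonometric polynomial $|S_PU|^2-e^{4\kappa A/3}$ has at most $4P$ zeros in $\T$, so $Z$ has at most $4P+1$ components. If $|Z|>0$, then Lemma \ref{lem:remez} gives
\[
\log\frac{C\ell}{|Z|}\geq\frac{cA}{1+P\ell}\geq c\min(A,\sqrt{R/P}).
\]
The right side divided by $\log\Lambda$ tends to infinity. Hence $|Z|$ is tiny.
\end{proof}

The Fourier coefficients of a distribution supported at one point form a polynomial, and a polynomial cannot be large at low frequencies only. We need the following analogue for thin sets.

\begin{cor}\label{cor:top}
Fix $0<\kappa\leq1$ and let $U$ satisfy \eqref{eq:peak1}. Assume that $\supp U$ is covered by $\nu$ arcs of tiny total length, where $\Lambda\nu^2\leq R^{1-\beta}$. If $|\hat U(m)|\geq e^{\kappa A}$ for some $|m|\leq R$, then $|\hat U(m)|\geq e^{\kappa A/2}$ for some $m$ with $P<|m|\leq R$.
\end{cor}

\begin{proof}
Otherwise Lemma \ref{lem:gap} applies, and $I$ is covered by $Z$ and the closed $\delta$-neighborhood of $\supp U$. Thus $2\ell-2\nu\delta$ is bounded above by a tiny quantity. This is impossible, since $\nu\delta/\ell\leq6h/\sqrt\Lambda$ and $\ell\geq1/R$.
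\end{proof}

We return to two variables. By an \emph{irregular piece} we mean a series $V=\chi T$, with $\chi\in\cG_H$ for a moderate $H$ and $\supp V\subset\supp W$, which has a huge coefficient at a frequency $\xi$ with $|\xi|$ moderate. For such a series we put
\[
A(R)=\log\max_{|\xi|\leq R}|\hat V(\xi)|.
\]
Let $R_0\geq\max(\Lambda,H^B)$ be any moderate integer for which $e^{A(R_0)}$ is huge. By Lemma \ref{lem:local}(1) we have $A(R)\leq CR^b$ for $R\geq R_0$. Hence $A(R)/R^\beta$ attains a maximum over the integers $R\geq R_0$. We call a maximizing $R$ a \emph{peak} of $V$, in analogy with the P\'olya peaks of entire functions, and we write $A=A(R)$.

A peak is moderate, because $R_0^{-\beta}\leq CR^{b-\beta}$. Furthermore $e^A$ is huge, and every row $V_{[n]}$ and column $V^{[m]}$ with index of modulus at most $R$ satisfies \eqref{eq:peak1}. We keep the notation \eqref{eq:scales}.

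\begin{lemma}\label{lem:cut}
Let $R$ be a peak of an irregular piece $V$. Assume that $|\hat V(m,n)|\geq e^{A/2}$ for some $m,n$ with $|m|\leq R$ and $P<|n|\leq R$. Then there is an irregular piece $V'$ such that $\supp V'\subset\supp V$ and $\pi_1\supp V'$ is thin. The same holds with the two variables interchanged.
\end{lemma}

\begin{proof}
Let $U=V_{[n]}$. By Lemma \ref{lem:local}(2) the coefficients of $U$ with frequency of modulus in $(P,R]$ are moderate. Thus $|m|\leq P$, and Lemma \ref{lem:gap} applies with $\kappa=1/2$. By Lemma \ref{lem:local}(3), $|S_PU|$ is moderate on $\pi_1\supp V$. Hence $I\cap\pi_1\supp V$ is contained in the thin set $Z$.

Fix a Gevrey function $\chi_0$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. The function $\chi_1(x)=\chi_0((x-x_0)/\ell)$ belongs to $\cG_{C/\ell}$. We set $V'=\chi_1(x)V$. Then $\supp V'\subset\supp V$ and $\pi_1\supp V'\subset Z$.

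It remains to find a huge coefficient of $V'$. Since $\delta<\ell/2$, the number
\[
\sum_j\hat V'(j,n)\hat\phi(j)e^{ijx_0}=(\chi_1U)*\phi(x_0)=U*\phi(x_0)
\]
has huge modulus. By Lemma \ref{lem:local}(1) and the inequality $b<\beta$, there is a moderate $R_1\geq R$ such that the terms with $|j|>R_1$ have modulus at most $\exp(-\frac12(|j|/R)^\beta)$. Their sum is $O(R)$. Therefore one of the coefficients $\hat V'(j,n)$ with $|j|\leq R_1$ is huge.
\end{proof}

\begin{theorem}\label{thm:poly}
The coefficients of $W$ have at most polynomial growth.
\end{theorem}

\begin{proof}
Assume the contrary. Then there is a sequence of integers $\Lambda\to\infty$ such that $\max_{|\xi|\leq\Lambda}|\hat W(\xi)|$ is huge and is attained at a point with $|\xi|=\Lambda$. Thus $W$ is an irregular piece. Let $R$ be a peak obtained from $R_0=\Lambda$. Either $R=\Lambda$ or $A(R)>A(R-1)$, so in both cases $|\hat W(m,n)|=e^A$ for a frequency with $\max(|m|,|n|)=R$. After passing to a subsequence we may assume by symmetry that $|n|=R$. Lemma \ref{lem:cut} gives an irregular piece $W'$ for which $\pi_1\supp W'$ is thin.

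Choose a peak $R$ of $W'$ so large that Corollary \ref{cor:top} applies to the rows of $W'$. We apply it with $\kappa=1$ to a row containing a coefficient of modulus $e^A$. This gives
\[
|\hat W'(m,n)|\geq e^{A/2}\quad\text{for some }P<|m|\leq R,\ |n|\leq R.
\]
Lemma \ref{lem:cut}, with the variables interchanged, now gives an irregular piece $W''$ for which both projections of the support are thin.

Choose a peak $R$ of $W''$ so large that Corollary \ref{cor:top} applies to both rows and columns. As before, there is a coefficient of modulus at least $e^{A/2}$ with $P<|m|\leq R$ and $|n|\leq R$. We apply the corollary with $\kappa=1/2$ to its column and obtain
\[
|\hat W''(m,n)|\geq e^{A/4}\quad\text{for some }P<|m|,|n|\leq R.
\]
But these coefficients are moderate by Lemma \ref{lem:local}(2), which is a contradiction.
\end{proof}

\section{A uniqueness result for power eccentricity}\label{sec:unique}

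We finish the proof of Theorem \ref{thm:unique} by showing that $W$ is square integrable. The tool is the following inequality, modeled on an argument of Kozma and Olevski\u{\i} \cite[Section 3]{KO}. The $L^2$ norms are taken with respect to normalized Lebesgue measure.

\begin{lemma}\label{lem:KO}
Let $0<\varepsilon<1$, $C_0>0$ and $d\in\{1,2\}$. Let $U\in\cU$ be a series on $\T^d$ with $|\hat U(\xi)|\leq C_0|\xi|^{C_0}$ for $|\xi|>R$. Assume that $f=S_NU$ satisfies $|f|\leq C_0$ on $\supp U$, and put $\sigma=R^{\varepsilon-1}$. If $R$ is large and $N\sigma$ is small, then
\[
\|f\|_2^2\leq C(1+N\sigma\|f\|_2)(1+\|S_RU\|_2).
\]
The constant $C$ and the two thresholds depend only on $C_0$, $\varepsilon$ and $\varphi$.
\end{lemma}

\begin{proof}
Define $g$ by $\hat g(\xi)=\hat U(\xi)\prod_{j=1}^d\hat\varphi(\sigma\xi_j)$. Since $\sigma|\xi|\geq|\xi|^\varepsilon$ for $|\xi|>R$, we have $\|g\|_2\leq1+\|S_RU\|_2$ by \eqref{eq:bump}. Since $N\sigma$ is small, Parseval's formula gives $\int g\bar f\geq\frac12\|f\|_2^2$.

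Every point of $\supp g$ differs from a point of $\supp U$ by at most $h\sigma$ in each coordinate. Taylor's formula therefore shows that
\[
|f|\leq C_0+\sum_{\gamma\neq0}\frac{(h\sigma)^{\gamma_1+\dots+\gamma_d}}{\gamma!}|\partial^\gamma f|\quad\text{on }\supp g.
\]
The sum has $L^2$ norm at most $(e^{dhN\sigma}-1)\|f\|_2\leq CN\sigma\|f\|_2$. The lemma now follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Recall that we have assumed $T\neq0$ and chosen $W=\chi_*T\neq0$. By Theorem \ref{thm:poly}, the growth condition in Lemma \ref{lem:KO} holds for $W$, and uniformly for its rows and columns with index of modulus at most $R$.

We first consider a row $U=W_{[n]}$ with $N=|n|$ large. Take $R=N^{1/\beta}$ and $0<2\varepsilon<1-\beta$, so that $N\sigma\to0$. By Lemma \ref{lem:local}(3), the polynomial $f=S_NU$ is bounded on $\supp U$ uniformly in $n$. By Lemma \ref{lem:local}(2), $\|S_RU\|_2\leq\|f\|_2+C\sqrt R$. Lemma \ref{lem:KO} gives
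\[
\|f\|_2^2\leq C(1+N\sigma\|f\|_2)(\|f\|_2+\sqrt R),
\]
and hence
\[
\|f\|_2^2\leq C(\sqrt R+N^2\sigma^2R)=C\big(N^{1/(2\beta)}+N^{2-(1-2\varepsilon)/\beta}\big).
\]
Both exponents are less than $1$. The same estimate holds for columns. Put $X(N)=1+\|S_NW\|_2$. Summing over rows and columns, we conclude that
\[
\theta=\limsup_{N\to\infty}\frac{\log X(N)}{\log N}<1.
\]

We next apply Lemma \ref{lem:KO} to $W$ itself, with $R=N^{3/2}$ and $0<\varepsilon<1/3$. The sums $S_NW$ are uniformly bounded on $\supp W$ by Lemma \ref{lem:local}(4). Thus
\begin{equation}\label{eq:X}
X(N)^2\leq C\big(1+N^{(3\varepsilon-1)/2}X(N)\big)X(N^{3/2})
\end{equation}
for large $N$. Comparing exponents and letting $\varepsilon\to0$, we get
\[
2\theta\leq\max(0,\theta-1/2)+3\theta/2.
\]
Since $0\leq\theta<1$, this forces $\theta=0$.

Now \eqref{eq:X} reduces to $X(N)^2\leq C_1X(N^{3/2})$ for large $N$ and a constant $C_1$. If the non-decreasing function $X$ were unbounded, we could start from a large $N$ with $X(N)\geq2C_1$ and iterate to obtain
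\[
X\big(N^{(3/2)^k}\big)\geq C_12^{2^k},\quad k=0,1,\dots,
\]
which contradicts $\theta=0$. Hence $X$ is bounded and $W\in L^2(\T^2)$. The sums $S_NW$ then converge to $W$ in $L^2$, and they tend to zero at every point by Lemma \ref{lem:local}(4). Therefore $W=0$. This contradiction shows that $T=0$.
\end{proof}

\end{document}
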